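\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newcommand\R{{\mathbf{R}}}
\newcommand\eps{{\varepsilon}}
\newcommand\cE{{\mathcal{E}}}
\newcommand\cK{{\mathcal{K}}}
\newcommand\cL{{\mathcal{L}}}
\newcommand\cN{{\mathcal{N}}}
\newcommand\cT{{\mathcal{T}}}
\newcommand\cD{{\mathcal{D}}}
\newcommand\cA{{\mathcal{A}}}
\newcommand\cM{{\mathcal{M}}}
\newcommand\re{\operatorname{Re}}

\theoremstyle{plain}
  \newtheorem{theorem}[subsection]{Theorem}
  \newtheorem{proposition}[subsection]{Proposition}
  \newtheorem{lemma}[subsection]{Lemma}
  \newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{remark}
  \newtheorem{remark}[subsection]{Remark}

\begin{document}

\title[Wave maps on curved spacetimes]{Global regularity of large energy wave maps on curved spacetimes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Wave maps from the Minkowski space $\R^{1+2}$ to a closed manifold are known to stay smooth unless a harmonic sphere bubbles off. We prove the same statement with Minkowski space replaced by an arbitrary smooth globally hyperbolic spacetime of dimension $1+2$, with no smallness or symmetry assumption. In particular, all smooth data for wave maps from such a spacetime to hyperbolic space have global smooth solutions. The main tools are a curved version of Tao's fungibility theorem for the bilinear $L^2$ Strichartz estimate, and a change of unknown which makes the wave map equation cubic.
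\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}

Let $(\cM,g)$ be a smooth globally hyperbolic Lorentzian manifold of dimension $1+2$, and let $Y$ be a closed Riemannian manifold, isometrically embedded in a Euclidean space. A \emph{wave map} is a map $\phi:\cM\to Y$ such that
$$ \Box_g\phi\perp T_\phi Y. $$
Smooth data on a spacelike Cauchy surface generate a unique smooth solution nearby, and the \emph{global regularity problem} asks whether it extends to all of $\cM$. In this dimension the energy is invariant under scaling, so the problem is critical. One of the reasons for studying it comes from general relativity: the vacuum Einstein equations with a spacelike Killing field reduce to a wave map into the hyperbolic plane, coupled to a curved metric in $1+2$ dimensions \cite{moncrief}.

\subsection{The flat case}

When $\cM$ is Minkowski space the problem is well understood. Following work of Tataru \cite{tataru1}, regularity for small energy was proved by Tao \cite{tao2} for spheres, by Krieger \cite{krieger} for the hyperbolic plane, and by Tataru \cite{tataru2} for general targets. Large solutions can blow up \cite{kst}, \cite{rs}. Sterbenz and Tataru \cite{st1}, \cite{st2} showed that a harmonic map must then bubble off. Large data regularity was also proved by Tao \cite{heatwave} for hyperbolic spaces and by Krieger and Schlag \cite{ks} for the hyperbolic plane.

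An ingredient in Tao's proof is his inverse theorem \cite{inverse} for the bilinear $L^2$ estimate. It implies that this estimate is \emph{fungible}: given one wave, time can be cut into boundedly many intervals, on each of which that wave interacts weakly with every transverse wave of higher frequency.

Much less is known on curved backgrounds. Gavrus, Jao and Tataru \cite{gjt} proved local well-posedness in $H^s\times H^{s-1}$ for $s>1$, which just misses the energy space. Critical results are available for small data on certain backgrounds with at least four space dimensions \cite{lawrie}, \cite{los}, and in $1+2$ dimensions under symmetry assumptions, see e.g.\ \cite{ags}. For a general metric in $1+2$ dimensions we know of no regularity theorem in the literature even for small energy.

\subsection{Main results}

Our main theorem is the following.

\begin{theorem}[Regularity or bubbling]\label{main}
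Let smooth wave map data be given on a smooth spacelike Cauchy surface of $\cM$, and suppose that the solution $\phi$ does not extend smoothly to all of $\cM$. Then there are a point $z_*$, coordinates in which $g(z_*)$ is the Minkowski metric, points $z_n\to z_*$, scales $r_n\to0$ and a number $c>0$ such that $\phi(z_n+r_n\,\cdot)$ converges strongly in $H^1_{\mathrm{loc}}((-c,c)\times\R^2)$ to a Lorentz transform of a non-constant finite energy harmonic map $\R^2\to Y$.
\end{theorem}

\begin{corollary}[Global regularity]\label{global}
Smooth data have a global smooth solution in each of the following cases.
\begin{itemize}
\item[(i)] $\cM$ is arbitrary, and the target is a hyperbolic space or a closed manifold of non-positive curvature.
\item[(ii)] $\cM=\R\times\Sigma$ with the product metric, $\Sigma$ is a complete surface, and the energy is less than that of every non-constant harmonic map $S^2\to Y$.
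\end{itemize}
\end{corollary}

\begin{proof}
A finite energy harmonic map on $\R^2$ extends to a conformal harmonic map on $S^2$ \cite{su}, and so is constant if $Y$ has non-positive curvature. For hyperbolic space, project to a closed quotient and lift the solution. In case (ii) the energy is conserved, and a Lorentz transform does not decrease the energy of a conformal harmonic map.
\end{proof}

\begin{remark}
The metric is given and smooth throughout. We make no claim about the coupled Einstein equations, or about continuous dependence on rough data.
\end{remark}

As in \cite{st1}, \cite{st2}, the main step concerns solutions whose energy is dispersed. Write $\partial=(\partial_t,\nabla)$, let $P_{\le k}$ be the usual smooth projection to spatial frequencies $|\xi|\lesssim2^k$, and put
$$ \|f\|_*:=\sup_{k\in\mathbf Z}2^{-k}\|P_{\le k}f\|_{L^\infty(\R^2)}\lesssim\|f\|_{L^2}. $$
A bounded sequence in $L^2$ tends to zero in this norm exactly when it tends weakly to zero after arbitrary translations and $L^2$-preserving dilations. Call a smooth metric on $[0,1]\times\R^2$ \emph{$\eta$-flat} if it has the form $-dt^2+h_{ab}dx^adx^b$, where $h_{ab}-\delta_{ab}$ is supported in $|x|\le1$ and has $C^{1000}$ norm at most $\eta$.

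\begin{theorem}[Dispersed solutions are regular]\label{dispersed}
For every $E\ge1$ there is an $\eta>0$ with the following property. Let $g$ be $\eta$-flat, and let $\phi$ be a smooth wave map on $[0,T)\times\R^2$ such that
\begin{equation}\label{hyp}
\begin{gathered}
T\le\eta,\qquad \phi\hbox{ is constant on }\{|x|\ge\eta\},\\
\|\partial\phi(t)\|_{L^2}\le E,\qquad\|\partial\phi(t)\|_*\le\eta\qquad(0\le t<T).
\end{gathered}
\end{equation}
Then $\phi$ extends smoothly past time $T$. Also, for each $k\ge0$, $\phi$ lies within $O_E(2^{-k/4})$ in $L^4_tL^\infty_x$ of a map with Lipschitz constant $O(2^k)$.
\end{theorem}

In Section \ref{bilinear} we prove fungibility on a curved background, by combining Schur's test with an energy flux bound. That the high frequency factor may be placed in $V^2$ without loss was shown in the flat case by Candy \cite{candy}, and applied to wave maps with Besov data by Candy and Herr \cite{ch}. The pairing of plane waves with fluxes goes back to \cite{tataru1}, \cite{kr}. We measure distance from the characteristic cone with an interpolation functional, so the spacetime Fourier transform is not needed.

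In Section \ref{unroll} we write $\phi$ as the endpoint of a broken geodesic whose segments are the Littlewood--Paley pieces of a vector-valued function $\Psi$. This is a form of Cartan's development. It is modelled on Tao's caloric gauge \cite{caloric}, and has the advantage that the pieces are exactly localised in frequency. Section \ref{induct} proves Theorem \ref{dispersed}, using the principle from \cite{st1} that dispersion suppresses balanced interactions and freezes the distribution of energy in frequency. Section \ref{bubble} deduces Theorem \ref{main} by adapting the argument of \cite{st2}.

\subsection{Notation}

Implied constants may depend on $Y$. We put $P_0:=P_{\le0}$ and $P_k:=P_{\le k}-P_{\le k-1}$ for $k\ge1$. We abbreviate $L^p_tL^q_x$ to $L^pL^q$, and write $u[t]=(u(t),\partial_tu(t))$. For a sequence, $\|\cdot\|$ is the $\ell^2$ norm.

\section{A bilinear estimate and its consequences}\label{bilinear}

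In Sections \ref{bilinear}--\ref{induct} the metric is $\eta$-flat with $\eta$ small, and spacetime norms are taken over $I\times\R^2$, where $I=[t_0,t_1)\subset[0,\eta]$. We use Lebesgue measure, and set
$$ \Box:=-\partial_t^2+\partial_ah^{ab}\partial_b,\qquad Q(u,v):=g^{\alpha\beta}\partial_\alpha u\,\partial_\beta v. $$
Thus $\Box_g-\Box$ is a vector field of size $O(\eta)$, and
\begin{equation}\label{null}
2Q(u,v)=\Box(uv)-u\Box v-v\Box u.
\end{equation}

For functions on $I$ with values in a Hilbert space, $U^p$ is the atomic space generated by the step functions whose values have $\ell^p$ norm one. The space $V^2$ consists of right-continuous functions whose extension by zero has finite quadratic variation. We recall the following facts from \cite[\S2]{hhk}.
\begin{itemize}
\item $U^2\subset V^2\subset U^4$. A unit vector of $V^2$ is a sum $\sum_{n\ge0}f_n$, where $f_n$ has $O(4^n)$ steps, each of size $O(2^{-n})$.
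\item If $f$ is absolutely continuous, then
$$\|f\|_{U^2}\lesssim\|f(t_0)\|+\sup_{\|v\|_{V^2}\le1}\Big|\int_I\langle\partial_tf,v\rangle\,dt\Big|.$$
\item $U^2$ and $V^2$ are preserved by restriction to intervals and by mollification.
\end{itemize}
Approximating by step functions on dyadic partitions, one sees that these spaces are also preserved by multiplication by Lipschitz operator-valued functions.

For $d\ge1$, let $f^d$ be obtained by setting $f$ to zero within $2/d$ of the endpoints of $I$ and then mollifying at scale $1/d$. Since $\|f(\cdot+s)-f\|_{L^2_t}\lesssim|s|^{1/2}\|f\|_{V^2}$, we have for $2\le p\le\infty$
\begin{equation}\label{moll}
\|f-f^d\|_{L^p_t}+d^{-1}\|\partial_tf^d\|_{L^p_t}+d^{-2}\|\partial_t^2f^d\|_{L^p_t}\lesssim d^{-1/p}\|f\|_{V^2}.
\end{equation}

\subsection{Plane waves}

For $\omega\in S^1$ let $\varphi_\omega$ solve $\partial_t\varphi_\omega=|\nabla\varphi_\omega|_h$ with $\varphi_\omega(0,x)=\omega\cdot x$. It differs from $t+\omega\cdot x$ by a function which is compactly supported in $x$ and is $O(\eta)$ in $C^{900}_{t,x,\omega}$. Writing $z=(t,x)$, put
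$$ \cE f(z):=(2\pi)^{-2}\int_{\R^2}e^{i|\xi|\varphi_{\xi/|\xi|}(z)}\hat f(\xi)\,d\xi. $$
For fixed $t$ this is a Fourier integral operator associated to a canonical graph. It is therefore bounded on $H^s$ for $|s|\le10$, also with a smooth amplitude of order zero inserted \cite{sogge}. By the eikonal equation, $\Box\cE$ has order one. In particular
\begin{equation}\label{fio}
\|\partial\cE f\|_{L^\infty L^2}+\|\Box\cE f\|_{L^\infty L^2}\lesssim\|\nabla f\|_{L^2}.
\end{equation}
We shall also let $f$ depend on $t$. We then write $\tilde\partial$ and $\tilde Q$ for derivatives and null forms computed with $f$ frozen.

Fix a small dyadic $\theta_0$. For dyadic arcs $\kappa,\kappa'\subset S^1$ of the same length $\theta\le\theta_0$, write $\kappa\sim\kappa'$ if they are at distance at least $10\theta$, and either $\theta=\theta_0$ or their parents are at distance less than $20\theta$. These pairs partition $S^1\times S^1$ off the diagonal. Let $f_\kappa$ be the Fourier restriction of $f$ to the sector over $\kappa$.

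We will often \emph{separate variables}. A bounded amplitude $a(z,\omega)$ which is smooth in $\omega\in2\kappa$ at scale $\theta$ has a Fourier expansion $\sum a_n(z)m_n(\omega)$ on $\kappa$, with $|m_n|\le1$ and $\|a_n\|_{L^\infty}\lesssim n^{-2}$.

\begin{lemma}[Flux bound]\label{flux}
Let $\kappa\sim\kappa'$ have length $\theta$. Let $\rho$ be a Lipschitz function such that for almost every $z$ we have $d\rho(z)=d\varphi_\omega(z)$ for some $\omega\in3\kappa$. Then for any integrable $H\ge0$,
$$ \int H(\rho)|\cE f_{\kappa'}|^2\,dz\lesssim\theta^{-2}\|H\|_{L^1(\R)}\|f\|_{U^2}^2. $$
\end{lemma}

\begin{proof}
We may take $f$ independent of time. For $w=\cE f'$, consider the energy current
$$J=\big(\tfrac12(|w_t|^2+|\nabla w|_h^2),\ -\re\bar w_th^{ab}\partial_bw\big).$$
By \eqref{fio}, $J$ and its divergence are $O(\|\nabla f'\|_{L^2}^2)$ in $L^\infty L^1$. The covector $\nu=\nabla\rho/\rho_t$ has unit length, so $J\cdot d\rho=\frac12\rho_t|\nabla w-\nu w_t|_h^2$. Integrating by parts against a primitive of $H$ composed with $\rho$, we get
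$$ \int H(\rho)|D\cE f'|^2\lesssim\|H\|_{L^1}\|\nabla f'\|_{L^2}^2,\qquad D:=\partial_1+i\partial_2-(\nu_1+i\nu_2)\partial_t. $$
The operator $D$ inserts an amplitude $i|\xi|V(z,\omega')$ into $\cE$. Since $\omega\mapsto\nabla\varphi_\omega/\partial_t\varphi_\omega$ is bi-Lipschitz, $|V|$ is comparable to $\theta$ on $2\kappa'$. Separating variables in $\theta/V$ gives $\cE f_{\kappa'}=\theta^{-1}\sum a_nD\cE f_n'$ with $\|\nabla f'_n\|_{L^2}\le\|f\|_{L^2}$, and the claim follows.
\end{proof}

\begin{lemma}[Kernel bound]\label{kernel}
Let $\kappa$ have length $\theta$. Let $K(z,z')$ be the kernel of $\cE\chi(D)\cE^*$, where $\chi$ is the product of bump functions adapted to $\mu/4\le|\xi|\le2\mu$ and to $2\kappa$. Put $R=\mu\theta^2|z-z'|$, and let $\rho_\pm$ be the maximum and minimum over $3\kappa$ of $\Theta(\omega):=\varphi_\omega(z)-\varphi_\omega(z')$. Then
$$ |K(z,z')|\lesssim\mu^2\theta\Big(\langle R\rangle^{-3/2}+\langle R\rangle^{-1/2}\sum_\pm\langle\mu\rho_\pm\rangle^{-2}\Big). $$
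\end{lemma}

\begin{proof}
We may assume $R\ge1$. In polar coordinates the phase is $r\Theta(\omega)$. The function $\Theta/|z-z'|$ is smoothly close to $s+y\cdot\omega$, where $(s,y)$ is a unit vector. If $|y|\le1/2$, integrate by parts in $r$. Otherwise one of $|\Theta'|$, $|\Theta''|$ is comparable to $|z-z'|$ throughout $3\kappa$. If this arc has no critical point, then $|\Theta'|\gtrsim\theta|z-z'|$ on $2\kappa$, and we integrate by parts in $\omega$.

If there is a critical point, then it is unique, and the critical value is $\rho_+$ or $\rho_-$. By stationary phase at scale $\theta$, the $\omega$ integral is
$$c\,\theta(Rr/\mu)^{-1/2}e^{ir\rho_\pm}+O(\theta R^{-3/2}),$$
where $c=O(1)$ does not depend on $r$. Now integrate in $r$.
\end{proof}

In particular $|K|\lesssim\mu^{3/2}|t-t'|^{-1/2}$, which gives the usual $L^4L^\infty$ Strichartz estimate by the Hardy--Littlewood--Sobolev inequality. Say that $f$ has \emph{frequency at most $\mu$} if $\hat f$ is supported in $|\xi|\le\mu$. For such $f$ and any partition of $S^1$ into arcs, Minkowski's inequality and $V^2\subset U^4$ give
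\begin{equation}\label{strich}
\Big\|\Big(\sum_\kappa\|\cE f_\kappa\|_{L^\infty_x}^2\Big)^{1/2}\Big\|_{L^4_t}\lesssim\mu^{3/4}\|f\|_{V^2}.
\end{equation}

The next proposition supplies curved analogues of the fungibility and concentration statements in \cite{inverse}. Note that the frequency of $f'$ is unrestricted.

\begin{proposition}[Fungibility and concentration]\label{fungi}
Let $\kappa\sim\kappa'$ have length $\theta$, and let $f$ have frequency at most $\mu$.
\begin{itemize}
\item[(i)] For disjoint intervals $I_1,\ldots,I_N$,
$$ \sum_n\sup_{\|f'\|_{L^2}\le1}\|\cE f_\kappa\,\cE f'_{\kappa'}\|_{L^2(I_n\times\R^2)}^2\lesssim N^{1/2}\frac\mu\theta\|f_\kappa\|_{U^2}^2. $$
\item[(ii)] Suppose that $\hat f$ is supported in $\mu/2\le|\xi|\le\mu$ and that $\|f'\|_{U^2}\le1$. Let $\Omega$ be a set on which $|\cE f'_{\kappa'}|\le\sigma\mu$. Then for all $N\ge1$,
$$ \|\cE f_\kappa\,\cE f'_{\kappa'}\|_{L^2(\Omega)}^2\lesssim(\sigma^2N^3\theta^{-4}+N^{-1/2})\frac\mu\theta\|f_\kappa\|_{U^2}^2. $$
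\end{itemize}
\end{proposition}

\begin{proof}
By summing over steps and over dyadic annuli, we may assume that $f$ is independent of time and that $\hat f$ is supported in $\mu/2\le|\xi|\le\mu$. For any weight $W\ge0$, the $TT^*$ method and Schur's test (with the test function $W^{1/2}$) give
$$ \int W|\cE f_\kappa|^2\lesssim\|f_\kappa\|_{L^2}^2\sup_{z'}\int|K(z,z')|W(z)\,dz. $$
For fixed $z'$, the functions $\rho_\pm$ obey the hypothesis of Lemma \ref{flux}.

For (i), take $W=\sum_n1_{I_n}|\cE(f'_n)_{\kappa'}|^2$, so that $\|W\|_{L^\infty L^1}\lesssim1$. Integrating in time, the region $R\le N$ contributes $O(N^{1/2}\mu/\theta)$. In the region $R>N$, the term $R^{-3/2}$ contributes $O(N^{-1/2}\mu/\theta)$. By Lemma \ref{flux} applied to each $f'_n$, the remaining term contributes
$$ \lesssim\mu^2\theta N^{-1/2}\cdot N\theta^{-2}\mu^{-1}=N^{1/2}\mu/\theta. $$

For (ii), take $W=1_\Omega|\cE f'_{\kappa'}|^2$. The region $R\le N$ has volume $O((N/\mu\theta^2)^3)$, and $W\le\sigma^2\mu^2$. For $R>N$ argue as before, now applying Lemma \ref{flux} only once.
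\end{proof}

Let $B_\theta(f,f'):=\sum|\cE f_\kappa||\cE f'_{\kappa'}|$, summed over the pairs $\kappa\sim\kappa'$ of length $\theta$. By Cauchy--Schwarz in $\kappa$, (i) holds for $B_\theta(f,f')$ with $\|f\|_{U^2}$ on the right. Applying this to the step functions in the decomposition of $f'\in V^2$, we obtain a geometric series, and so
\begin{equation}\label{uv}
\|B_\theta(f,f')\|_{L^2}\lesssim(\mu/\theta)^{1/2}\|f\|_{U^2}\|f'\|_{V^2}.
\end{equation}
The covectors $d\varphi_\omega$ are null, so $Q(\varphi_\omega,\varphi_{\omega'})$ vanishes to second order at $\omega=\omega'$. Separating variables, we find
\begin{equation}\label{qb}
|\tilde Q(\re\cE f,\re\cE f')|\lesssim\sum_\theta\theta^2\sum_nn^{-2}B_\theta(m_{\theta,n}|\nabla|f,m'_{\theta,n}|\nabla|f'),
\end{equation}
with Fourier multipliers bounded by one. If on the left we keep only pairs of directions at distance $O(\theta')$, then only $\theta\lesssim\theta'$ occur on the right.

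\subsection{Distance from the cone}

The product of two nearly parallel waves can be large in $L^2$, but it is then nearly a solution itself. To quantify this, put
$$ \cK(u,m):=\inf_F\big(\|u-F\|_{L^2}+m^{-1}\|\Box F\|_{L^2}\big), $$
where $F\in H^2(I\times\R^2)$ vanishes near the endpoints of $I$. We must also allow rough coefficients. Let $\|b\|_\cA$ be the least constant which bounds $\|b\|_{L^\infty}$ and, for every $d\ge1$, the infimum over $b'$ of
$$ \|b'\|_{L^\infty}+d^{1/4}\|b-b'\|_{L^4L^\infty}+d^{-3/4}\|\partial b'\|_{L^4L^\infty}+d^{-3/2}\|\Box b'\|_{L^2L^\infty}. $$

\begin{proposition}[Product estimate]\label{product}
Let $1\le\mu\le\lambda$, let $f_1,f_2$ have frequencies at most $\mu,\lambda$, and put $w_i=\re\cE f_i$. Then for $0<d\le\lambda$,
$$ \cK(bw_1w_2,\lambda d)\lesssim\mu^{3/4}d^{-1/4}\|b\|_\cA\,X, $$
where $X$ is the smaller of $\|f_1\|_{U^2}\|f_2\|_{V^2}$ and $(\lambda/\mu)^{1/2}\|f_1\|_{V^2}\|f_2\|_{U^2}$.
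\end{proposition}

\begin{proof}
Normalise $X=\|b\|_\cA=1$. By \eqref{strich} we have $\|w_1w_2\|_{L^4L^2}\lesssim\mu^{3/4}$, so for $d\le1$ we can take $F=0$. Let $d\ge1$, and put
$$\theta:=(d/\mu)^{1/2},\qquad A:=\mu^{3/4}d^{-1/4}=(\mu/\theta)^{1/2}.$$
Remove from $w_1w_2$ the pairs $\kappa\sim\kappa'$ of length greater than $\theta$, if there are any. By \eqref{uv}, used in either order, this changes the product by $O(A)$ in $L^2$. Call the remainder $\Pi(f_1,f_2)$. It is a sum over neighbouring sectors of width $O(\theta)$. At each time we therefore have
\begin{equation}\label{bern}
\|\Pi(f_1,f_2)\|_{L^2_x}\lesssim\mu\theta^{1/2}\|f_1\|_{L^2}\|f_2\|_{L^2}=Ad^{1/2}\|f_1\|_{L^2}\|f_2\|_{L^2},
\end{equation}
and the same holds with smooth amplitudes inserted. By \eqref{moll}, the function $F_0:=\Pi(f_1^d,f_2^d)$ is within $O(A)$ of $w_1w_2$ in $L^2$.

Now expand $\Box F_0$. By \eqref{qb} and \eqref{uv}, the term involving $\tilde Q$ has $L^2$ norm $O(\mu\lambda\theta^2A)=O(\lambda dA)$. Each other term has either an amplitude of size $O(\lambda)$ and at most one time derivative on the $f_i^d$, or a bounded amplitude and two such derivatives. By \eqref{bern} and \eqref{moll}, these terms are also $O(\lambda dA)$.

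Finally take $F=b'F_0$. Then
$$bw_1w_2-F=(b-b')w_1w_2+b'(w_1w_2-F_0)$$
is $O(A)$ in $L^2$. From \eqref{strich} and \eqref{bern} we have $\|\partial F_0\|_{L^4L^2}\lesssim\lambda\mu^{3/4}$ and $\|F_0\|_{L^\infty L^2}\lesssim Ad^{1/2}$. Hence $\Box F=b'\Box F_0+2Q(b',F_0)+F_0\Box b'$ is $O(\lambda dA)$ in $L^2$.
\end{proof}

\begin{lemma}[Pairing]\label{pair}
Let $G\in L^2$ and $u\in H^2(I\times\R^2)$. Suppose that $\cK(G,m)\le Am^{-1/4}$ and $\cK(u,m)\le Bm^{-1/4}$ for all $m\le M$, and that $\|\Box u\|_{L^2}\lesssim BM^{3/4}$. Then $|\int G\Box u|\lesssim ABM^{1/2}$.
\end{lemma}

\begin{proof}
For $m=2^{-n}M$ let $F_m$ nearly attain $\cK(u,m)$. Put $u_M=u-F_M$, and $u_m=F_{2m}-F_m$ for $m<M$. Then $\Box u=\sum\Box u_m$ in $L^2$, and
$$\|u_m\|_{L^2}+m^{-1}\|\Box u_m\|_{L^2}\lesssim Bm^{-1/4}.$$
If $F$ nearly attains $\cK(G,m)$, then $\int G\Box u_m=\int(G-F)\Box u_m+\int u_m\Box F$, which is $O(ABm^{1/2})$. Now sum in $m$.
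\end{proof}

\subsection{Solution norms}

Let $S(t)$ be the propagator of $\Box$ from time $0$, acting on pairs, and let $\mathbf A(t)$ be its generator. Let $\mathcal H_k$ be the Hilbert space with norm comparable to $\|\cdot\|_{L^2\times H^{-1}}+2^{-5k}\|\cdot\|_{H^5\times H^4}$. For a real pair $\mathbf u(t)$, the $U_k$ and $V_k$ norms are the norms of $S(t)^{-1}\mathbf u(t)$ in $U^2(\mathcal H_k)$ and $V^2(\mathcal H_k)$. An \emph{$l$-test function} is the first component of an element of the unit ball of $V_l$. Put
$$ n_l(F):=\sup_v\Big|\int vP_lF\Big|+2^{-l/2}\|P_lF\|_{L^2}, $$
where $v$ ranges over $l$-test functions. For $\Psi\in C^2(\bar I;H^2)$ write $\psi_k:=P_k\Psi$, and set
\begin{align*}
c_k=c_k(I)&:=2^k\|\psi_k[\cdot]\|_{U_k}+2^{-k/2}\|\Box\psi_k\|_{L^2},\\
e_k(t)&:=2^k\|\psi_k(t)\|_{L^2}+\|\partial_t\psi_k(t)\|_{L^2}.
\end{align*}

\begin{lemma}[Linear theory]\label{linear}\leavevmode
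\begin{itemize}
\item[(i)] A unit vector of $U_k$ has the form $\re(\cE f,\tilde\partial_t\cE f+if)$. Here $f=\sum_{n\ge0}f_n$, where $f_n$ has frequency at most $2^{k+n}$ and $\|f_n\|_{U^2}\lesssim2^{-5n}$. The same holds for $V_k$ and $V^2$.
\item[(ii)] Symbols of order zero supported where $\langle\xi\rangle$ is comparable to $2^k$ act boundedly on $U_k$, on $V_k$, and on the norm defining $c_k$. Also, $\partial_t\psi_k$ is $O(c_k)$ times a $k$-test function.
\item[(iii)] $c_l\lesssim e_l(t_0)+n_l(\Box_g\Psi)+\eta\sum_k2^{-2|k-l|}c_k$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\mathbf E(t)f=\re(\cE f,\partial_t\cE f+if)$. At $t=0$ this is a small perturbation of the real-linear isomorphism $f\mapsto(\re f,-(1+|\nabla|)\operatorname{Im}f)$ from $H^s$ to $H^s\times H^{s-1}$. Since $\Box\cE$ has order one, $\partial_t\mathbf E-\mathbf A\mathbf E$ is bounded between these spaces. So $S(t)^{-1}\mathbf E(t)$ is Lipschitz in $t$, and has a Lipschitz inverse for $t\le\eta$. This gives (i).

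An operator $B(t)$ is bounded on the adapted $U^2$ and $V^2$ spaces whenever $B$ and $\partial_tB+[B,\mathbf A]$ are bounded, since $S^{-1}BS$ is then Lipschitz. The usual commutator estimates let us apply this to the given symbols, and to $2^{-k}\mathbf A\tilde P_k$, where $\tilde P_k$ is a fattened projection. This gives (ii).

For (iii), write $\Box\psi_l=P_l\Box_g\Psi+(\Box P_l-P_l\Box_g)\Psi$. The second term gives the last sum by the energy estimate. For the first term use $U^2$ duality, identifying duals by the symplectic form, which $S(t)$ preserves. The criterion above also applies to $2^l\tilde P_l:\mathcal H_l^*\to\mathcal H_l$, and this operator converts the dual functions to $l$-test functions.
\end{proof}

The factor $2^{-5n}$ in (i) beats every power of the frequency in our estimates. We may therefore apply these estimates to $\psi_k$ and to $k$-test functions as if $f$ had frequency at most $2^k$. Observe also that $\partial\psi_k-\tilde\partial\psi_k$ is $O(2^{-k}c_k)$ in $L^\infty L^2$ and $O(c_k)$ in $L^\infty$.

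The norm $c_k$ does not become small on short intervals. We therefore introduce $\delta_k:=c_k^{1/3}\gamma_k^{2/3}$, where
\begin{align*}
\gamma_k:={}&2^{k/4}\|\psi_k\|_{L^4L^\infty}+2^{-3k/4}\|\partial\psi_k\|_{L^4L^\infty}\\
&+2^{-k/2}\Big(\|\Box\psi_k\|_{L^2}+\|\partial\psi_k\|_{L^2}+\sup_{\|\nabla f\|_{L^2}\le1}\|Q(\psi_k,\cE f)\|_{L^2}\Big).
\end{align*}
To measure the null form, put
$$\|G\|_{Z_k}:=\|G\|_{L^4L^2}+\sup_{0<d\le2^k}d^{1/4}\cK(G,2^kd),$$
and for $i\le k$ put
\begin{align*}
\eps_{ik}:={}&2^{-i/2}\|Q(\psi_i,\psi_k)\|_{L^2}+2^{-3i/4}\big\||\partial\psi_i||\partial\psi_k|\big\|_{L^2}\\
&+2^{-i/4}\sup_{\|G\|_{Z_k}\le1}\Big|\int GQ(\psi_i,\psi_k)\Big|.
\end{align*}

\begin{proposition}[Null form estimates]\label{nullform}\leavevmode
\begin{itemize}
\item[(i)] $\gamma_k\lesssim\delta_k\lesssim c_k$. If $I_1,\ldots,I_N\subset I$ are disjoint, then
$$\sum_n\delta_k(I_n)^2\lesssim N^{2/3}c_k(I)^2.$$
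\item[(ii)] $\eps_{ik}\lesssim\delta_ic_k$.
\item[(iii)] Suppose that $\|c\|\le F$ and $0\le k-i\le m$. Suppose also that $|I|$, $\sup_t\|\partial\Psi\|_*$ and $\sup_l2^{-l/2}\|\Box\psi_l\|_{L^2}$ are at most $\beta$. Then $\eps_{ik}\to0$ as $\beta\to0$, uniformly for fixed $F$ and $m$.
\end{itemize}
\end{proposition}

\begin{proof}
By \eqref{strich}, \eqref{qb} and Proposition \ref{fungi}(i), we have $\sum_n\gamma_k(I_n)^2\lesssim N^{1/2}c_k(I)^2$. H\"older's inequality then gives (i).

For (ii), write $u=\psi_i$, $v=\psi_k=\re\cE f$, $\mu=2^i$ and $\lambda=2^k$. The first two terms of $\eps_{ik}$ are $O(\gamma_ic_k)$, by the definition of $\gamma_i$ and the atomic structure of $U^2$. For the third, let $v'=\re\cE f^\mu$. By \eqref{moll} and \eqref{fio},
$$ \|\partial(v-v')\|_{L^pL^2}+\mu^{-1}\|\Box v'\|_{L^pL^2}\lesssim\mu^{-1/p}c_k\qquad(p=2,4). $$
From \eqref{null} we have $2Q(u,v)=\Box(uv')+r$, where
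$$r=2Q(u,v-v')-u\Box v'-v'\Box u.$$
Place $u$ and $\partial u$ in $L^4L^\infty$. In the last term, place $\Box u$ in $L^2$ and $v'$ in $L^4L^\infty$ or $L^\infty$. This gives
$$ \|r\|_{L^{4/3}L^2}\lesssim\mu^{1/4}\gamma_ic_k,\qquad\|r\|_{L^2}\lesssim\mu^{1/2}\gamma_ic_k. $$
The first bound controls $\int Gr$. The second shows that $\|\Box(uv')\|_{L^2}\lesssim\mu^{1/2}\gamma_ic_k$. By Proposition \ref{product} we can apply Lemma \ref{pair} to $G$ and $uv'$ with, up to constants,
$$ A=\lambda^{1/4},\qquad B=\mu^{-1/4}\lambda^{-3/4}c_ic_k,\qquad M=\mu\lambda(\gamma_i/c_i)^{4/3}. $$
Since $ABM^{1/2}=\mu^{1/4}\delta_ic_k$, we obtain (ii).

For (iii), we first show that $\|Q(u,v)\|_{L^2}=o(\mu^{1/2})$. We may pass freely between $Q$ and $\tilde Q$, since $|I|\to0$. Fix $\eps>0$. Expand using \eqref{qb} and Lemma \ref{linear}(i), and split the first factor into dyadic annuli. By \eqref{uv}, up to an error $\eps\mu^{1/2}$ in $L^2$ we are left with $O_{\eps,F,m}(1)$ products as in Proposition \ref{fungi}(ii). In each of them $\theta$ is bounded below, the annulus has radius comparable to $\mu$, and $f'$ has frequency $O(\mu)$, with constants depending on $\eps,F,m$.

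Take $N$ large and then $\sigma$ small. These products then contribute at most $\eps\mu^{1/2}$, outside the set of times at which some normalised second factor exceeds the threshold in that proposition. By \eqref{strich} this set of times has measure $O_{\eps,F,m}(\mu^{-1})$. On it we use $\|Q(u,v)\|_{L^2_x}\lesssim\beta\mu F$. This proves the claim.

By \eqref{null} it follows that $\|\Box(uv)\|_{L^2}=o(\mu^{1/2})$. Also $u\Box v+v\Box u$ is $o(\mu^{1/4})$ in $L^{4/3}L^2$. Lemma \ref{pair} with $M=o(\mu\lambda)$ now controls the third term of $\eps_{ik}$. The second term is $O(|I|^{1/4}F^2)$.
\end{proof}

\section{Unrolling the map}\label{unroll}

Fix an orthonormal frame $p_{-1}$ at a point $y_0\in Y$, and let $\Psi\in H^2(\R^2;\R^{\dim Y})$. At each $x$ we define frames $p_k$ recursively. The frame $p_k$ is the parallel transport of $p_{k-1}$, for unit time, along the geodesic whose initial velocity has components $\psi_k$ in the frame $p_{k-1}$. Since $\sum|\psi_k|<\infty$, the frames converge to a frame $p$. We denote its base point by $\cD\Psi$.

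Suppose now that $\Psi\in C^2_tH^2_x$, and that $\sup_k\|\psi_k\|_{L^\infty}$ is less than a small constant depending on $Y$. Let $\vartheta_\alpha$ and $\tau$ be the components in the frame $p$ of $\partial_\alpha\cD\Psi$ and of the tangential part of $\Box_g\cD\Psi$. Thus $\cD\Psi$ is a wave map exactly when $\tau=0$. We suppress tensor indices.

\begin{lemma}[The cubic equation]\label{structure}
We have $\vartheta_\alpha=(1+\cL)\partial_\alpha\Psi$ and $\tau=\Box_g\Psi+\cN(\Psi)$, where
\begin{align*}
\cL f&=\sum_{i\le j}b_{ij}\psi_jP_if,\\
\cN(\Psi)&=\sum_{i\le j,\ i\le k}\big(R_{ijk}(p_{i-1})+b_{ijk}\big)\psi_jQ(\psi_i,\psi_k)+\sum_{i\le j}b_{ij}\psi_j\Box_g\psi_i.
\end{align*}
The $R_{ijk}$ range over a finite set of smooth functions on the frame bundle. Each of $b_{ij},b_{ijk}$ is a smooth function of $p_{i-1},\psi_i,\ldots,\psi_j$ which vanishes when $\psi_i=\cdots=\psi_j=0$. Its partial derivatives of order $n$ are $O_n(\exp(C_n\sum_{l=i}^j|\psi_l|))$.
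\end{lemma}

\begin{proof}
Parametrise the broken geodesic by $s\ge-1$, so that its velocity has components $\psi(s)=\psi_k$ on $(k-1,k]$. Define $\vartheta_\alpha(s)$ and $\tau(s)$ as above. Let $A_\alpha(s)$ be the connection coefficients of the frame, $\sigma$ the divergence of $A$, and $R$ the curvature tensor in the frame. The structure equations read
$$ \partial_s\vartheta_\alpha=\partial_\alpha\psi+A_\alpha\psi,\qquad\partial_sA_\alpha=R(\psi,\vartheta_\alpha). $$
Since $\tau=\operatorname{div}\vartheta+A^\alpha\vartheta_\alpha$, taking divergences gives
\begin{align*}
\partial_s\tau&=\Box_g\psi+\sigma\psi+2A^\alpha\partial_\alpha\psi+A^\alpha A_\alpha\psi+R(\psi,\vartheta^\alpha)\vartheta_\alpha,\\
\partial_s\sigma&=R(\psi,\tau-A^\alpha\vartheta_\alpha)+R(\partial^\alpha\psi,\vartheta_\alpha)+(\partial^\alpha R)(\psi,\vartheta_\alpha).
\end{align*}
Here $\partial^\alpha R$ is linear in $(\vartheta^\alpha,A^\alpha)$. The systems for $(\vartheta,A)$ and $(\tau,\sigma)$ have zero initial data and the same homogeneous part, which is off-diagonal and of size $O(|\psi|)$. By Duhamel's formula,
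\begin{align*}
\vartheta_\alpha(j)&=\sum_{i\le j}G_{ij}\partial_\alpha\psi_i,\qquad A_\alpha(j)=\sum_{i\le j}G'_{ij}\partial_\alpha\psi_i,\\
\tau(j)&=\sum_{i\le j}G_{ij}\Box_g\psi_i+\sum_{i\le k\le j}H_{ikj}Q(\psi_i,\psi_k).
\end{align*}
The coefficients depend on $p_{i-1},\psi_i,\ldots,\psi_j$. They obey the stated derivative bounds by Gronwall's inequality.

Put $G_{i,i-1}=1$ and $G'_{i,i-1}=0$. The increments of $G_{ij}$ and $G'_{ij}$ in $j$ vanish when $\psi_j=0$. Since the homogeneous part is off-diagonal, the increment of $G_{ij}$ also vanishes to second order at $\psi_i=\cdots=\psi_j=0$. So it has the form $b_{ij}\psi_j$.

For $j>k$ the increment of $H_{ikj}$ vanishes when $\psi_j=0$. When $\psi_k=0$ we have $H_{ikk}=2G'_{i,k-1}$. Telescoping these, we can write $H_{ik\infty}=\sum_{j\ge i}h_{ijk}$, where $h_{ijk}$ depends on $p_{i-1},\psi_i,\ldots,\psi_j$ and vanishes when $\psi_j=0$. Let $R_{ijk}\psi_j$ be its linear part at $\psi_i=\cdots=\psi_j=0$, and $b_{ijk}\psi_j$ the remainder. Steps on which $\psi$ vanishes identically have no effect, so $R_{ijk}$ depends only on the order relations between $i,j,k$.
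\end{proof}

By Gronwall's inequality, a partial derivative of $p_j$ of order at most three in the variables $\psi_i,\ldots,\psi_j$ is $O(2^{(j-i)/100})$. Hence at each time, for $b=b_{ij}$ or $b_{ijk}$,
\begin{align}
\|\nabla^nb\|_{L^\infty_x}&\lesssim2^{nj}2^{(j-i)/100}\sum_{i\le l\le j}\|\psi_l\|_{L^\infty_x}&&(0\le n\le3),\label{bbound}\\
\|\nabla^np_j\|_{L^\infty_x}&\lesssim2^{nj}\sum_{l\le j}2^{-9(j-l)/10}\|\psi_l\|_{L^\infty_x}&&(1\le n\le3).\label{pbound}
\end{align}
We also have
\begin{equation}\label{abound}
\|R_{ijk}(p_{i-1})\|_\cA\lesssim(1+\max_{l<i}c_l)^2.
\end{equation}
To see this, take $b'=R_{ijk}(p_{\min(n,i-1)})$ with $2^n\le d<2^{n+1}$. Then use the chain rule, the bound $|p_l-p_{l-1}|\lesssim|\psi_l|$, the $L^4L^\infty$ bounds on $\psi_l$ and $\partial\psi_l$, and the Bernstein bound $\|\Box\psi_l\|_{L^2L^\infty}\lesssim2^{3l/2}c_l$.

From here to the end of Section \ref{induct}, $o(1)$ denotes a quantity which tends to zero with $\eta$ for fixed $E$.

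\begin{proposition}[Existence of the unrolled map]\label{lift}
Let $\phi$ be a smooth map obeying \eqref{hyp}, with value $y_0$ at infinity and with $\eta$ small depending on $E$. Then $\phi=\cD\Psi$ for some $\Psi\in C^\infty([0,T);H^2)$ with
$$ \|\partial\Psi(t)\|_{L^2}\le2E,\qquad\|\Psi(t)\|_{L^2}+\|\partial\Psi(t)\|_*=o(1). $$
For any function obeying these bounds, $\|\cL\|_{L^2\to L^2}=o(1)$.
\end{proposition}

\begin{proof}
We use a continuity argument in the open set $\mathcal O\subset H^2$ defined by
$$\|\nabla\Psi\|_{L^2}<CE,\qquad\|\Psi\|_{L^2}+\|\nabla\Psi\|_*<\beta,$$
where $C$ is large and $\beta$ is small depending on $E$. On $\mathcal O$ we have $\|\psi_k\|_{L^\infty}\lesssim\beta$. Recall that if $\|\nabla^nu_j\|_{L^2}\le2^{(n-s)j}a_j$ for $0\le n\le3$, where $0<s<3$, then $\|\sum u_j\|_{H^s}\lesssim\|a\|$.

By \eqref{bbound} and Bernstein's inequality,
$$ \|\nabla^n(b_{ij}\psi_jP_if)\|_{L^2}\lesssim\beta2^{nj}2^{-9(j-i)/10}(2^j\|\psi_j\|_{L^2})\|P_if\|_{L^2}. $$
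So $\cL$ has norm $O(\beta E)$ on $L^2$ (by Cauchy--Schwarz) and on $H^{1/2}$. The same computation for $A_\alpha$ gives $\|\nabla p\|_{L^2}\lesssim_E1$.

Let $s=3/2$ or $2$. If constants may depend on $\|\Psi\|_{H^s}$, the factor $2^{(j-i)/100}$ can be dropped from \eqref{bbound}. It follows that $\cL$ maps $H^{2-s}$ to $H^s$. Hence $(1+\cL)^{-1}=1-\cL(1+\cL)^{-1}$ is bounded on $H^2$. In the same way $p-p_{-1}=\sum(p_k-p_{k-1})$ lies in $H^2$. Differentiating these series, we see that $p$ and $\cL$ depend smoothly on $\Psi\in\mathcal O$.

Next we join $\phi(0)$ to the constant map. The mean oscillation of $\phi(0)$ on any disc is $\lesssim\eta+\sum_{n\ge0}\min(\eta,2^{-n}E)=o(1)$. So, with $\varrho_r$ a mollifier at scale $r$, we can let $\phi_r$ be the nearest point projection to $Y$ of
$$y_0+(1-r)\varrho_r*(\phi(0)-y_0),\qquad0\le r\le1.$$
Its gradient is $O(E)$ in $L^2$. Its mean oscillation is $o(1)$, so $\|\nabla\phi_r\|_*=o(1)$. Also $\|\partial_r\phi_r\|_{L^2}\lesssim\eta+\min(E,\eta^2r^{-2})$. Following first this path and then $\phi(t)$, we obtain a piecewise smooth path from $y_0$ of $L^2$ length $o(1)$, which we still call $\phi$.

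Along this path, solve the ordinary differential equation
$$\dot\Psi=(1+\cL)^{-1}(p^{\mathsf T}\dot\phi)$$
in $H^2$, starting from zero. Here $p^{\mathsf T}$ takes inner products with the frame vectors. At each $x$, both $\cD\Psi$ and $\phi$ move with velocity equal to the tangential projection of $\dot\phi$, so they agree. It remains to show that $\Psi$ stays well inside $\mathcal O$, and stays bounded in $H^2$ on compact parts of the path.

We have $\|\Psi\|_{L^2}=o(1)$ and
\begin{equation}\label{grad}
(1+\cL)\nabla\Psi=p^{\mathsf T}\nabla\phi,
\end{equation}
so $\|\nabla\Psi\|_{L^2}\le2\|\nabla\phi\|_{L^2}$. The translates and dilates of $p$, multiplied by a fixed Schwartz function, lie in a fixed compact subset of $L^2$. Therefore $\|p^{\mathsf T}\nabla\phi\|_*=o(1)$.

To bound $P_{\le k}\cL\nabla\Psi$, estimate the terms with $j\le k$ in $L^\infty$. Estimate those with $j>k$ in $L^{4/3}$, using $\|\psi_j\|_{L^2}\lesssim_E2^{-j}$ and $\|\nabla\psi_i\|_{L^4}\lesssim_E\beta^{1/2}2^{i/2}$. Bernstein's inequality then gives $\|\cL\nabla\Psi\|_*\lesssim_E\beta^{3/2}$. So $\Psi$ stays well inside $\mathcal O$.

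The right side of \eqref{grad} is bounded in $H^1$ on compact parts of the path. Inverting $1+\cL$ on $H^{1/2}$ bounds $\Psi$ in $H^{3/2}$. Then $\cL:H^{1/2}\to H^{3/2}$ and \eqref{grad} bound it in $H^2$.

Finally, $\beta$ can be taken to be $o(1)$. The bounds on $\partial_t\Psi$ then follow from the differential equation.
\end{proof}

\section{Dispersed solutions}\label{induct}

Each \emph{term} of $\cN(\Psi)$ has the form $\cT=b\psi_jZ$. Here $b$ is one of $R_{ijk}(p_{i-1})$, $b_{ijk}$, $b_{ij}$, and in the first case we call the term \emph{cubic}. If $Z=Q(\psi_i,\psi_k)$, put $\eps=\eps_{ik}$. If $Z=\Box_g\psi_i$, put $k=i$ and
$$\eps=2^{-i/2}(\|\Box\psi_i\|_{L^2}+\|\partial\psi_i\|_{L^2})\lesssim\delta_i.$$
Let $k^*=\max(j,k)$. Let $i^*=\min(j,k)$ for cubic terms, and $i^*=j$ otherwise. Finally let $w(n):=\min(2^{n/4},2^{-2n})$.

\begin{proposition}[Nonlinear estimate]\label{terms}
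For every term we have
\begin{align}
n_l(\cT)&\lesssim(1+\max_{n\le i^*}c_n)^2\,2^{-(i^*-i)/5}w(l-k^*)\,c_j\eps,\label{term1}\\
2^{-l/2}\|P_l\cT\|_{L^2}&\lesssim2^{-(k^*-i)/5}w(l-k^*)\|\psi_j\|_{L^\infty}^{1/4}c_j^{3/4}\eps.\label{term2}
\end{align}
\end{proposition}

\begin{proof}
Let $v$ be $P_l$ of an $l$-test function. By \eqref{strich},
\begin{equation}\label{pv}
\|\psi_jv\|_{L^4L^2}\lesssim2^{-j/4}\min(1,2^{(l-j)/4})c_j.
\end{equation}
We also have $\|Z\|_{L^2}\lesssim2^{i/2}\eps$, and
\begin{equation}\label{holder}
\Big|\int b\psi_jvZ\Big|\le\|b\|_{L^4L^\infty}\|\psi_jv\|_{L^4L^2}\|Z\|_{L^2}.
\end{equation}

Suppose first that $l\le k^*+5$ and $k\le\max(j,l)+5$. Then $k^*=\max(j,l)+O(1)$, and the minimum in \eqref{pv} is $O(w(l-k^*))$. If the term is not cubic, then \eqref{bbound} gives
$$\|b\|_{L^4L^\infty}\lesssim2^{(j-i)/100}2^{-i/4}\max_{n\le j}c_n,$$
and \eqref{holder} suffices. If it is cubic, apply Proposition \ref{product}, using the first form of $X$ when $j\le l$ and the second when $l<j$. In both cases
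$$ \cK(b\psi_jv,m)\lesssim2^{(l-j)/4}m^{-1/4}\|b\|_\cA c_j\qquad(m\le2^{2k}). $$
Hence, by \eqref{pv},
$$ 2^{i/4}\|b\psi_jv\|_{Z_k}\lesssim2^{(i-i^*)/4}2^{(l-k^*)/4}\|b\|_\cA c_j. $$
The required bound now follows from \eqref{abound} and the definition of $\eps_{ik}$.

In the remaining cases put $L=\max(k,l)$. The integral vanishes unless $b$, or a metric coefficient in $Z$, has frequency $\gtrsim2^L$. The high frequency part of the metric is $O(2^{-10L})$, and is harmless in view of the second term in the definition of $\eps$. For the high frequency part of $b$, use \eqref{holder} together with \eqref{bbound} or \eqref{pbound} for $n=3$. This gains a factor $2^{3(j-L)}$, which suffices because
$$2^{3(j-L)}\min(1,2^{(l-j)/4})\lesssim2^{j-k^*}w(l-k^*).$$

For \eqref{term2}, test instead against $v$ of frequency $2^l$ with $\|v\|_{L^2}\le2^{-l/2}$. By Bernstein's inequality,
\begin{align*}
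\|\psi_jv\|_{L^2}&\lesssim2^{-l/2}\min(\|\psi_j\|_{L^\infty},2^{l-j}c_j)\\
&\lesssim2^{-j/2}2^{-|j-l|/4}\|\psi_j\|_{L^\infty}^{1/4}c_j^{3/4}.
\end{align*}
Place $b$ in $L^\infty$ and $Z$ in $L^2$, and split into the same cases. Since $\|\psi_j\|_{L^\infty}\lesssim c_j$, this also completes the proof of \eqref{term1}.
\end{proof}

\subsection{Reduction to counting intervals}

Let $\phi$ be as in Theorem \ref{dispersed} and $\Psi$ as in Proposition \ref{lift}. Then $\Box_g\Psi=-\cN(\Psi)$ and $\|e(t)\|\lesssim E$. Put
$$ \Delta(K):=(1+\|c_{\le K}\|)^3\|\delta_{\le K}\|. $$
Sum \eqref{term1}, using Proposition \ref{nullform}(ii) and Cauchy--Schwarz in the lower indices. With Lemma \ref{linear} this gives
\begin{equation}\label{basic}
c_l\lesssim e_l(t_0)+\sum_kw(l-k)(\eta+\Delta(\infty))c_k.
\end{equation}
So there are constants $\eps_1,C_1$ such that $\Delta(\infty)\le\eps_1$ implies
\begin{equation}\label{prop}
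\|c\|\le C_1E,\qquad\|2^kc_k\|\lesssim\|2^ke_k(t_0)\|.
\end{equation}
For the second bound, use the weights $\min(2^k,2^K)$ and let $K\to\infty$.

Choose $\eps_2$ with $(1+2C_1E)^3\eps_2\le\eps_1$. As $\Psi$ is smooth with values in $H^2$, both $\|c(I)\|$ and $\|\delta(I)\|$ are continuous in the right endpoint of $I$. When $I$ shrinks to a point they tend to $O(E)$ and $0$ respectively. Cut $[0,T)$ greedily into consecutive intervals with $\|\delta\|=\eps_2$, which we call \emph{full}, followed possibly by a last interval with $\|\delta\|\le\eps_2$. By continuity, \eqref{prop} holds on each of them. It now suffices to prove the following.

\begin{proposition}[Boundedly many intervals]\label{count}
If $\eta$ is small depending on $E$, then there are $O_E(1)$ full intervals.
\end{proposition}

Indeed, iterating \eqref{prop} then shows that $\|c\|\lesssim_E1$ and $\|2^kc_k\|<\infty$ on $[0,T)$. The second bound makes $\sum\|\psi_k\|_{L^\infty}$ and $\sum\|\partial\psi_k\|_{L^4L^\infty}$ finite. Hence $\partial\phi\in L^4L^\infty$, and $\phi$ continues smoothly by the classical energy estimates. The first bound shows that the base point of $p_k$ is the approximation required in Theorem \ref{dispersed}.

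To prove Proposition \ref{count}, suppose that there is a union $J_0$ of $N^L$ consecutive full intervals. The integers $N,L$ will be chosen depending only on $E$. Then $\|c(J_0)\|\lesssim_E1$. Since $\|\psi_j\|_{L^\infty}=o(1)$, \eqref{term2} gives $\sup_l2^{-l/2}\|\Box\psi_l\|_{L^2}=o(1)$ on $J_0$. So Proposition \ref{nullform}(iii) applies.

Let $m$ be an integer tending to infinity sufficiently slowly as $\eta\to0$. Call a term \emph{unbalanced} if $i^*\le i+m$ and $k^*\ge i+3m$. Such a term is linear in $\psi_{k^*}$, and otherwise involves only indices at most $k^*-2m$.

The other terms contribute $o(1)$ to $\|(n_l(\cN))_l\|$ on every subinterval of $J_0$. Indeed, those with $i^*>i+m$ gain a factor $2^{-m/10}$ in \eqref{term1}, while those with $k^*<i+3m$ have $\eps=o(1)$.

\begin{lemma}[Low frequencies control higher ones]\label{triangular}
Let $I\subset J_0$, and suppose that $\Delta(K)\le\eps_1$ on $I$. Then for $l\le K+m$,
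$$ c_l\lesssim\sum_k2^{-|l-k|/8}e_k(t_0)+r_l,\qquad\hbox{where }\|r\|=o(1). $$
In particular $\|c_{\le K+m}\|\le2C_1E$, if $C_1$ was chosen large enough.
\end{lemma}

\begin{proof}
By the preceding discussion, \eqref{basic} holds with $\Delta(k-2m)$ in place of $\Delta(\infty)$, up to an error which is $o(1)$ in $\ell^2$. Restrict it to $l\le K+2m$. The terms $k>K+2m$ contribute $O_E(2^{(l-K-2m)/4})$. The other terms can be inverted by a Neumann series, whose kernel is $O(2^{-|l-k|/8})$. The resulting error $O_E(2^{(l-K-2m)/8})$ is $o(1)$ in $\ell^2(l\le K+m)$.
\end{proof}

Fix a smooth non-increasing $\chi$ which equals $1$ on $(-\infty,-1/2]$ and $0$ on $[-1/4,\infty)$. Let $a_K$ be the Fourier multiplier with symbol $\chi((\log_2\langle\xi\rangle-K)/m)$.

\begin{lemma}[Energy does not move in frequency]\label{frozen}
The quantity $\|\partial a_K\Psi(t)\|_{L^2}^2$ varies by $o(1)$ on $J_0$, uniformly in $K$.
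\end{lemma}

\begin{proof}
Write $a=a_K$. By Lemma \ref{linear}(ii), $a\Psi$ obeys the same bounds as $\Psi$ up to constants, including the hypotheses of Proposition \ref{nullform}(iii). For the map $\cD(a\Psi)$ we have
$$ \tau=\cN(a\Psi)-a\cN(\Psi)+[\Box_g,a]\Psi. $$
We claim that $\|(n_l(\tau))_l\|=o(1)$ on every subinterval of $J_0$. The commutator is $o(1)$ in $L^\infty L^2$, so only the unbalanced terms need attention.

Write an unbalanced term of $\cN(\Psi)$ as $\cT[\psi_{k^*}]$. The corresponding term of $\cN(a\Psi)$ is $\cT[a\psi_{k^*}]$, because either $a\psi_{k^*}=0$ or $a$ is the identity on all the lower pieces. Let $a^*$ be the value of the symbol at $|\xi|=2^{k^*}$. Then
$$ \cT[a\psi_{k^*}]-a\cT[\psi_{k^*}]=\cT[(a-a^*)\psi_{k^*}]-(a-a^*)\cT[\psi_{k^*}]. $$
At frequency $2^l$, the symbol $a-a^*$ has seminorms $O((1+|l-k^*|)/m)$. The estimates for an unbalanced term are linear in the norm of its highest factor. Summing, we obtain $O_E(1/m)$, which proves the claim.

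By the energy identity, the energy of $\cD(a\Psi)$ changes over a subinterval by
$$-\int\tau\cdot(1+\cL)\partial_ta\Psi+o(1),$$
where $\cL$ is formed from $a\Psi$. We have $\int\tau\cdot\partial_ta\Psi=o(1)$ by the claim and Lemma \ref{linear}(ii). The claim also shows that $\tau=o(1)$ in $L^2H^{-1/2}$. Placing $b_{ij}$ and $\partial_t\psi_i$ in $L^4L^\infty$ and $\psi_j$ in $L^\infty L^2$, we find
$$ \|\cL\partial_ta\Psi\|_{L^2H^{1/2}}\lesssim_E\sum_{i\le j}2^{-(j-i)/3}c_ic_j\lesssim_E1. $$
So the energy varies by $o(1)$. By Proposition \ref{lift}, this energy equals $\frac12\|\partial a\Psi\|_{L^2}^2+o(1)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{count}]
We construct intervals $J_0\supset J_1\supset\cdots\supset J_L$ and integers $-1=K_0<K_1<\cdots<K_L$. The interval $J_s$ will be a union of $N^{L-s}$ full intervals, and will satisfy
$$ \|\delta_{\le K_s}(J_s)\|\le\eps_2/4. $$

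Suppose that $J_s,K_s$ are given, with $s<L$, and work on $J_s$. Since $\|\delta\|\ge\eps_2$, there is a least $K'>K_s$ with $\|\delta_{\le K'}\|>\eps_2/2$. Starting from $\Delta(-1)=0$, Lemma \ref{triangular} and induction on $K$ show that $\Delta(K)\le\eps_1$ for every $K<K'$. Thus the conclusion of that lemma holds for $l\le K_{s+1}:=K'+m-1$.

Split $J_s$ into $N$ intervals, each containing the same number of full intervals. By Proposition \ref{nullform}(i), on one of them we have $\|\delta_{\le K_{s+1}}\|^2\lesssim N^{-1/3}E^2$. If $N$ is large depending on $E$, we can take this interval to be $J_{s+1}$.

Let $t_s$ be the left endpoint of $J_s$. By the choice of $K'$ and Lemma \ref{triangular},
$$ \eps_2^2\lesssim\sum_{K_s<l\le K'}c_l(J_s)^2\lesssim\sum_{K_s-m/10\le k\le K'+m/10}e_k(t_s)^2+o(1). $$
On the frequencies in the last sum, $a_{K_s}=0$ and $a_{K_{s+1}}=1$. Since $\|\Psi\|_{L^2}=o(1)$, Plancherel's theorem gives
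$$ \|\partial a_{K_{s+1}}\Psi(t_s)\|_{L^2}^2-\|\partial a_{K_s}\Psi(t_s)\|_{L^2}^2\gtrsim\eps_2^2. $$
By Lemma \ref{frozen} we may replace $t_s$ by $t_0$. Summing in $s$ gives $L\eps_2^2\lesssim E^2$, which is a contradiction if $L$ is large depending on $E$.
\end{proof}

This completes the proof of Theorem \ref{dispersed}.

\section{Removing the dispersion hypothesis}\label{bubble}

We will use a standard extension of data. Suppose that smooth data are given near a closed disc of radius comparable to $r$, and that the tangential derivative on the boundary has squared $L^2$ norm at most $\eps/r$, with $\eps$ small. The boundary loop then has small oscillation. Interpolate radially to a constant, project to $Y$, smooth, and cut off the velocity. This gives smooth data which are unchanged near the disc, are constant at distance more than $r$ from it, and have energy $O(\eps)$ outside it.

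\begin{lemma}[Compactness]\label{compact}
There is an $\eps_0>0$ with the following property. Let $g_n=-dt^2+h_n$ converge smoothly to the Minkowski metric on the unit ball. Let $\phi_n$ be smooth wave maps for $g_n$ there, with energy at most $\eps_0$ on $\{t=0\}$. Suppose that $X\phi_n\to0$ in $L^2$ for a smooth timelike vector field $X$. Then a subsequence converges strongly in $H^1$ on the ball of radius $1/20$.
\end{lemma}

\begin{proof}
Extend the data from a disc of suitably chosen radius in $(1/2,3/4)$, and cut off the metric. The extended solutions have energy $O(\eps_0)$. After a fixed rescaling, Theorem \ref{dispersed} with $E=1$ therefore applies in both time directions. By finite speed of propagation and the Arzel\`a--Ascoli theorem, a subsequence of the $\phi_n$ converges in $L^4L^\infty$ on the ball of radius $1/10$.

Let $u=\phi_n-\phi_{n'}$, and let $\zeta$ be a cutoff. Since $\Box_{g_n}\phi_n$ is bounded in $L^\infty L^1$, integration by parts gives $\int\zeta\,\partial^\alpha u\cdot\partial_\alpha u\to0$, with indices raised by the Minkowski metric. But $\partial^\alpha u\cdot\partial_\alpha u+C|Xu|^2\gtrsim|\partial u|^2$ for large $C$.
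\end{proof}

The next lemma is a form of Lemaire's theorem \cite{lemaire}; compare \cite{st2}.

\begin{lemma}[No self-similar solutions]\label{self}
Suppose that $u\in H^1$ of the unit disc, and that $u(x/t)$ is a weak wave map on the open Minkowski cone. Then $u$ is constant.
\end{lemma}

\begin{proof}
The map $u$ is weakly harmonic for the Klein metric, and hence smooth in the interior \cite{helein}. Pass to conformal polar coordinates $(s,\omega)$, where $|x|/t=2s/(1+s^2)$. The Hopf differential is holomorphic, so $\int|s\partial_su|^2d\omega=\int|\partial_\omega u|^2d\omega$ on each circle. The $H^1$ hypothesis then gives $\int|\nabla u|^2/(1-s)<\infty$ in these coordinates.

It follows that $u$ has constant trace. Cutting off at distance $\eps$ from the boundary and letting $\eps\to0$, we also see that its extension by this constant is weakly harmonic on $\R^2$. The extension is smooth by \cite{helein}, and is constant by unique continuation \cite{sampson}.
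\end{proof}

We now prove Theorem \ref{main}. Suppose, say, that $\phi$ fails to extend to the future of the Cauchy surface $\Sigma$. The points $z$ for which a smooth solution exists near $J^-(z)\cap J^+(\Sigma)$ form an open set. Minimise a time function over the complement of this set in some compact $J^-(z)\cap J^+(\Sigma)$. We obtain a first singular point $z_*$, such that $\phi$ is smooth near every other point of its causal past.

Take Gaussian coordinates $g=-dt^2+h$ with $z_*=0$ and $h(0)$ Euclidean. Reverse time, so that the solid light cone from $z_*$ lies in $t\ge0$, and let $S_t$ be its sections. Under rescaling about the origin, the metric and the cone converge smoothly to the flat ones away from the vertex.

By the energy identity and Gronwall's inequality, the energy on $S_t$ is bounded and has a limit as $t\to0$, and the total flux through the boundary of the cone is finite. Constants may now depend on this energy bound. Put
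$$ q:=\tfrac12\big|\nabla\phi+\tfrac xt\partial_t\phi\big|^2+\tfrac12\big(1-\tfrac{|x|^2}{t^2}\big)|\partial_t\phi|^2,\qquad G(t):=\int_{S_t}q\,dx. $$
Since $|x|/t\le1+o(1)$ on $S_t$, we have $G(t)\ge-o(1)$ as $t\to0$.

\begin{proposition}[Timelike energy is present]\label{timelike}
$\limsup_{t\to0}G(t)>0$.
\end{proposition}

\begin{proof}
Suppose that $G(t)\to0$. As the flux is finite, there are times $t_n\to0$ at which the tangential derivative on $\partial S_{t_n}$ has squared $L^2$ norm $o(1/t_n)$. Extend the data from $S_{t_n}$ as above, and evolve towards $t=0$. This gives solutions $\phi_n$ which agree with $\phi$ in the cone. The total energy and the energy on $S_t$ both vary by $o(1)$. So the energy outside $S_t$ remains $o(1)$ for as long as $\phi_n$ exists in $0<t\le t_n$.

We claim that $\|\partial\phi_n(t)\|_*\to0$ uniformly over such times. Take any times $t=t(n)$, centres $x_n$ and scales $r_n$, and let $(V_0,V)$ be a weak limit of the rescaled $(\partial_t\phi_n,\nabla\phi_n)$. Since $G\to0$, all but $o(1)$ of the energy lies within $o(t)$ of the circle $|x|=t$. So the limit vanishes unless, along a subsequence, $r_n/t\to0$ and $x_n/t$ tends to a unit vector $\omega$. In that case $V=-\omega V_0$. As $V$ is curl-free and square integrable, this forces $V=0$ and $V_0=0$, which proves the claim.

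Rescale by $t_n^{1/2}$ and cut off the metric. For large $n$, Theorem \ref{dispersed} shows that $\phi_n$ is smooth down to and past $t=0$. Its data agree with those of $\phi$ near $S_{t_n}$, so it extends $\phi$ to a neighbourhood of $z_*$. This is a contradiction.
\end{proof}

We now use the multiplier from \cite{st2},
$$ X_\eps:=\rho_\eps^{-1}\big((t+\eps)\partial_t+x\cdot\nabla\big),\qquad\rho_\eps:=\big((t+\eps)^2-|x|^2\big)^{1/2}. $$
Contract the stress-energy tensor with $X_\eps$. For the flat metric, the resulting current has divergence $\rho_\eps^{-1}|X_\eps\phi|^2$, and its energy on $S_t$ is
$$W_\eps(t):=\int_{S_t}\rho_\eps^{-1}\big(tq+\tfrac\eps2|\partial\phi|^2\big)\,dx.$$
Suppose that $\eps$ and $t'\le t$ tend to zero with bounded ratios. Then $X_\eps$ is uniformly smooth and timelike after rescaling, so the flux and the errors from the metric tend to zero. Hence
\begin{equation}\label{mono}
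W_\eps(t)+\int_{t'}^t\int_{S_s}\rho_\eps^{-1}|X_\eps\phi|^2\,dx\,ds=W_\eps(t')+o(1).
\end{equation}

By Proposition \ref{timelike}, there are $t_n\to0$ with $G(t_n)\ge c_0>0$. Fix a large $R$, let $t'\in[t_n/R,t_n]$, and apply \eqref{mono} with $\eps=\beta t'$ for a small constant $\beta$. This gives
$$ c_0\lesssim W_\eps(t_n)\le W_\eps(t')+o(1)\lesssim\beta^{-1/2}G(t')+\beta^{1/2}+o(1). $$
So for large $n$ we have $G\ge c_1$ on $[t_n/R,t_n]$, where $c_1>0$ does not depend on $R$.

Next apply \eqref{mono} with $\eps=t'=t_n/R$, noting that $W_\eps(\eps)\lesssim1$. We find that $W_\eps\lesssim1$ on $[\eps,t_n]$. By the pigeonhole principle, the spacetime integral in \eqref{mono} is $O(1/\log R)$ on some interval $[s,2s]\subset[\sqrt R\,\eps,t_n]$.

Rescale this interval to $[1,2]$, and let $R\to\infty$ slowly with $n$. We obtain rescalings $\phi_n$ of $\phi$ such that $X_0\phi_n\to0$ in $L^2$ on compact subsets of $\{|x|<t,\ 1\le t\le2\}$. By the bound on $W_\eps$, the region $|x|\ge\gamma t$ contributes at most $O((1-\gamma)^{1/2})+o(1)$ to $G$. So for some fixed $\gamma<1$,
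\begin{equation}\label{nontrivial}
\int_{|x|\le\gamma t}|\partial\phi_n|^2\,dx\gtrsim c_1\qquad(1\le t\le2).
\end{equation}

Choose $\gamma_n\to1$ so slowly that $t\mapsto\int_{|x|\le\gamma_nt}|X_0\phi_n|^2dx$ tends to zero in $L^1([1,2])$. By the Hardy--Littlewood maximal inequality, there are times $s_n\in[5/4,7/4]$ at which its maximal function tends to zero. Pass to a subsequence so that $s_n\to s_*$, and so that the energy densities at time $s_n$ converge weakly to a measure $\nu$.

Suppose that $\nu$ had no atom of mass at least $\eps_0$ in $|x|<s_*$. Then Lemma \ref{compact} would give strong convergence near each point of that open disc. The weak limit of the $\phi_n$ is annihilated by $X_0$. It would thus be a self-similar weak wave map of finite energy, and it would be non-constant by \eqref{nontrivial}. This contradicts Lemma \ref{self}.

Let $x_*$ be such an atom. Choose a small closed disc around $x_*$ containing no other atom of mass at least $\eps_0/2$. Let $r_n$ be the least radius for which some disc $B(x_n,r_n)$, centred in this one, has energy $\eps_0/2$ at time $s_n$. Then $r_n\to0$ and $x_n\to x_*$.

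Consider the maps $\phi_n(s_n+r_nt,x_n+r_nx)$. At time zero they have energy at most $\eps_0/2$ on each unit disc in any bounded region, and energy exactly $\eps_0/2$ on the unit disc at the origin. By the choice of $s_n$, their derivatives along the constant timelike vector $X_0(s_*,x_*)$ tend to zero in $L^2_{\mathrm{loc}}$.

By Lemma \ref{compact}, a subsequence converges strongly in $H^1_{\mathrm{loc}}$ on a slab $|t|<c$. The limit is a weak wave map of finite energy, and it is non-constant by the local energy inequality. It is annihilated by a constant timelike vector, so it is a Lorentz transform of a finite energy weakly harmonic map on $\R^2$. This map is smooth by \cite{helein}, and Theorem \ref{main} follows.

\begin{thebibliography}{99}

\bibitem{ags} L. Andersson, N. Gudapati, J. Szeftel, \emph{Global regularity for the $2+1$ dimensional equivariant Einstein-wave map system}, Ann. PDE \textbf{3} (2017).

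\bibitem{candy} T. Candy, \emph{Multi-scale bilinear restriction estimates for general phases}, Math. Ann. \textbf{375} (2019).

\bibitem{ch} T. Candy, S. Herr, \emph{On the division problem for the wave maps equation}, Ann. PDE \textbf{4} (2018).

\bibitem{gjt} C. Gavrus, C. Jao, D. Tataru, \emph{Wave maps on $(1+2)$-dimensional curved spacetimes}, Anal. PDE \textbf{14} (2021).

\bibitem{hhk} M. Hadac, S. Herr, H. Koch, \emph{Well-posedness and scattering for the KP-II equation in a critical space}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{26} (2009).

\bibitem{helein} F. H\'elein, \emph{R\'egularit\'e des applications faiblement harmoniques entre une surface et une vari\'et\'e riemannienne}, C. R. Acad. Sci. Paris \textbf{312} (1991).

\bibitem{kr} S. Klainerman, I. Rodnianski, \emph{Bilinear estimates on curved space-times}, J. Hyperbolic Differ. Equ. \textbf{2} (2005).

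\bibitem{krieger} J. Krieger, \emph{Global regularity of wave maps from $\R^{2+1}$ to $H^2$. Small energy}, Comm. Math. Phys. \textbf{250} (2004).

\bibitem{ks} J. Krieger, W. Schlag, \emph{Concentration compactness for critical wave maps}, European Mathematical Society, 2012.

\bibitem{kst} J. Krieger, W. Schlag, D. Tataru, \emph{Renormalization and blow up for charge one equivariant critical wave maps}, Invent. Math. \textbf{171} (2008).

\bibitem{lawrie} A. Lawrie, \emph{The Cauchy problem for wave maps on a curved background}, Calc. Var. Partial Differential Equations \textbf{45} (2012).

\bibitem{los} A. Lawrie, S.-J. Oh, S. Shahshahani, \emph{The Cauchy problem for wave maps on hyperbolic space in dimensions $d\ge4$}, Int. Math. Res. Not. (2018).

\bibitem{lemaire} L. Lemaire, \emph{Applications harmoniques de surfaces riemanniennes}, J. Differential Geom. \textbf{13} (1978).

\bibitem{moncrief} V. Moncrief, \emph{Reduction of Einstein's equations for vacuum space-times with spacelike $U(1)$ isometry groups}, Ann. Physics \textbf{167} (1986).

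\bibitem{rs} I. Rodnianski, J. Sterbenz, \emph{On the formation of singularities in the critical $O(3)$ $\sigma$-model}, Ann. of Math. \textbf{172} (2010).

\bibitem{su} J. Sacks, K. Uhlenbeck, \emph{The existence of minimal immersions of $2$-spheres}, Ann. of Math. \textbf{113} (1981).

\bibitem{sampson} J. H. Sampson, \emph{Some properties and applications of harmonic mappings}, Ann. Sci. \'Ecole Norm. Sup. \textbf{11} (1978).

\bibitem{sogge} C. D. Sogge, \emph{Fourier integrals in classical analysis}, Cambridge University Press, 1993.

\bibitem{st1} J. Sterbenz, D. Tataru, \emph{Energy dispersed large data wave maps in $2+1$ dimensions}, Comm. Math. Phys. \textbf{298} (2010).

\bibitem{st2} J. Sterbenz, D. Tataru, \emph{Regularity of wave-maps in dimension $2+1$}, Comm. Math. Phys. \textbf{298} (2010).

\bibitem{tao2} T. Tao, \emph{Global regularity of wave maps II. Small energy in two dimensions}, Comm. Math. Phys. \textbf{224} (2001).

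\bibitem{caloric} T. Tao, \emph{Geometric renormalization of large energy wave maps}, Journ\'ees \'Equations aux d\'eriv\'ees partielles (2004), Exp. XI.

\bibitem{inverse} T. Tao, \emph{An inverse theorem for the bilinear $L^2$ Strichartz estimate for the wave equation}, arXiv preprint, 2009.

\bibitem{heatwave} T. Tao, \emph{Global regularity of wave maps III--VII}, arXiv preprints, 2008--2009.

\bibitem{tataru1} D. Tataru, \emph{On global existence and scattering for the wave maps equation}, Amer. J. Math. \textbf{123} (2001).

\bibitem{tataru2} D. Tataru, \emph{Rough solutions for the wave maps equation}, Amer. J. Math. \textbf{127} (2005).

\end{thebibliography}

\end{document}
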